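\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem*{Que}{Question}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\operatorname{Int}}

\title{EZ-structures and commuting flows\\ without common fixed points.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lima proved in 1964 that every continuous action of $\R^k$ on a compact surface of non-zero Euler characteristic has a fixed point. We show that his theorem is false in high dimensions. There are continuous actions of $\R^2$ without fixed points on:
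\begin{itemize}
\item the sphere $S^n$, for every $n\geq 18$.
\item the closed disk $\D^n$, for every $n\geq 19$.
\end{itemize}
The proof adapts the method by which Farrell and Lafont turn an equivariant compactification of a group into an action on a disk. We apply it to a new compactification of the group $\R^2$, on whose boundary the group has no fixed point.
\end{abstract}

\section{Introduction.}

An action of $\R^2$ is the same thing as a pair of commuting flows, and a fixed point of the action is a point at rest for both. By the Lefschetz theorem, a single flow on a compact manifold of non-zero Euler characteristic has a fixed point. Lima [14] proved that on surfaces this remains true for continuous actions of $\R^k$. His theorem raises the following:

\begin{Que}
Does every continuous action of $\R^k$ on a compact manifold of non-zero Euler characteristic have a fixed point?
\end{Que}

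We will answer this question by compactifying the group. A closed subset $Z$ of a compact metrizable space $\bar X$ is a {\it Z-set} if there is a homotopy $G_t:\bar X\to\bar X$ with $G_0=Id$ and $G_t(\bar X)\cap Z=\emptyset$ for $t>0$. A {\it Euclidean retract} (ER) is a finite dimensional contractible ANR. The following is modelled on the Z-structures of Bestvina [4] and on their equivariant form, due to Farrell-Lafont [10].

\begin{Def}
A {\it weak EZ-structure} on $\R^2$ is a pair $(\bar X,Z)$, together with a continuous action of $\R^2$ on $\bar X$, such that:
\begin{itemize}
\item $\bar X$ is a compact ER.
\item $Z$ is an invariant Z-set in $\bar X$.
\item $\bar X-Z=P\times\R^2$, where $P$ is a compact polyhedron (the {\it fiber}) and $\R^2$ acts by translating the second factor.
\end{itemize}
\end{Def}

The word ``weak'' records that we have dropped the axiom that translates of a compact set become small near $Z$. For an abelian group that axiom would make the action on $Z$ trivial, and we want the opposite. Our main result is:

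\begin{Thm}
The group $\R^2$ acts continuously and without fixed points on $S^n$ for every $n\geq 18$, and on $\D^n$ for every $n\geq 19$.
\end{Thm}

Disks and even dimensional spheres have non-zero Euler characteristic, so the answer to the Question is negative. Theorem 1.1 is an immediate consequence of the next two statements, applied with $m\geq 16$.

\begin{Thm}
Let $(\bar X,Z)$ be a weak EZ-structure on $\R^2$ whose fiber is a subpolyhedron of $\R^m$, where $m\geq 3$ and $m\geq\dim Z$. Then there is a continuous action of $\R^2$ on $\D^{m+3}$, and a closed invariant set $\Delta\subset S^{m+2}$ equivariantly homeomorphic to $Z$, such that the action on $\D^{m+3}-\Delta$ is free and proper.
\end{Thm}

\begin{Thm}
There is a weak EZ-structure $(\bar X,Z)$ on $\R^2$ whose fiber is a subpolyhedron of $\R^{16}$, such that $\dim Z\leq 4$ and $\R^2$ has no fixed point in $Z$.
\end{Thm}

Theorem 1.2 is proved in section 2. The argument is the fattening and doubling of Farrell-Lafont [10, section 2], with a change that compensates for the missing axiom. The new work is in Theorem 1.3. We construct its boundary in section 3, and attach the interior in section 4.

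The earlier results on the Question go in the positive direction. Plante [18] extended Lima's theorem on surfaces to connected nilpotent Lie groups. Bonatti [5] found common zeros for two commuting real analytic vector fields in dimensions at most four. Molino-Turiel [15] bounded the least dimension of an orbit of a smooth action. For the differentiable problem and its local form in dimension three, see Bonatti-Santiago [6] and Alvarez-Bonatti-Santiago [1]. To our knowledge no counterexample was known in any dimension, even among continuous actions. Commuting {\it diffeomorphisms} of a disk need not have a common fixed point, since Oliver [17] showed that $\mathbb Z_{30}\times\mathbb Z_{30}$ acts on a disk without one. That method cannot produce flows, because a torus acting on a disk always has a fixed point.

We stress that our actions are continuous, which is the setting of Lima's theorem. We do not settle the version of the Question for $C^1$ vector fields. We record one consequence of Theorem 1.1:

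\begin{Cor}
Let $M$ be one of the manifolds in Theorem 1.1.
\begin{itemize}
\item Every simply connected nilpotent Lie group of dimension at least two acts on $M$ without fixed points.
\item Every neighborhood of the identity in $Homeo(M)$ contains two commuting homeomorphisms with no common fixed point.
\end{itemize}
\end{Cor}

Indeed, such a Lie group maps onto $\R^2$. For the second assertion, if the lattices $h\mathbb Z^2$ had fixed points for a sequence $h\to 0$, then any limit of these points would be fixed by $\R^2$.

\section{A weak EZ-structure gives an action on a disk.}

Throughout this section $(\bar X,Z)$, $P$ and $m$ are as in Theorem 1.2, and $G_t$ is a homotopy pushing $\bar X$ off $Z$. Note that $P$ is contractible, since $P\times\R^2$ is homotopy equivalent to $\bar X$.

In [10] the interior of the compactification may be replaced by any equivariantly homotopy equivalent space. This is no longer allowed here, since a homotopy in $P$ need not be small near $Z$. We will only use replacements of the following kind.

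\begin{Def}
A {\it thickening} of $P$ is a compact manifold $W$ containing $P$ in its interior, with a homotopy $D_t$ from $Id_W$ to a retraction $p:W\to P$, such that $p\circ D_t=p$ for all $t$ and $D_t(W)\subset\Int W$ for $t>0$.
\end{Def}

\begin{Lem}[Fattening and doubling the fiber]
There are thickenings $W$ and $W'$ of $P$, of dimensions $m$ and $m+1$, such that $\partial W'$ is the double of $W$. The retraction of $W'$ restricts on each half of the double to the retraction of $W$.
\end{Lem}

\begin{proof}
Let $W$ be a regular neighborhood of $P$ in $\R^m$. It is the mapping cylinder of a map $\partial W\to P$ (see Cohen [8]). Let $f:W\to[0,1]$ be the cylinder coordinate, equal to $0$ on $\partial W$ and to $1$ on $P$. Let $D_t$ slide points along the cylinder, so that $f(D_tw)=t+(1-t)f(w)$. Put
$$W'=\{(w,s)\in W\times\R:\ |s|\leq f(w)\},\qquad D'_t(w,s)=(D_tw,(1-t)s).$$
The required properties are immediate.
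\end{proof}

Given any thickening $W$, embed $W\times\R^2$ in $(W\times\R^2)^+\times\bar X$, using the inclusion into the one point compactification and the map $p\times Id$. The closure of the image is a compact metrizable space
$$\bar X_W=(W\times\R^2)\cup Z.$$
The map $p\times Id$ extends to $\bar p:\bar X_W\to\bar X$, and a sequence converges to $z\in Z$ exactly when its image under $\bar p$ does. In particular, translation extends to a continuous action on $\bar X_W$ which agrees with the given one on $Z$.

\begin{Lem}[Changing the fiber]
The space $\bar X_W$ is a compact ER, and $B_W=(\partial W\times\R^2)\cup Z$ is a Z-set in it.
\end{Lem}

\begin{proof}
Put $G'_0=Id$. For $0<t\leq 1$, put $G'_t=G_t$ on $Z$, and
$$G'_t(w,x)=\begin{cases}
(D_{\max(t,t|x|)}w,\ x) & \text{if } |x|\leq 1/t,\\
G_{t\min(1,t|x|-1)}(p(w),x) & \text{if } |x|\geq 1/t.
\end{cases}$$
For $t>0$ this is continuous, and its image lies in $\Int W\times\R^2$. It is also continuous at $t=0$. This is clear at points of $W\times\R^2$. At points of $Z$ it holds because $\bar p\,G'_t(q)=G_s(\bar p\,q)$ for some $s\in[0,t]$.

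So $B_W$ is a Z-set, and $\bar X_W$ is dominated through arbitrarily small homotopies by the contractible manifold $\Int W\times\R^2$. By Hanner's criterion [11] it is a contractible ANR. It is finite dimensional because $Z$ is.
\end{proof}

We now need the following result of Ancel-Guilbault [2]. A {\it Z-compactification} of a space is a compact ANR obtained from it by adding a Z-set, called the boundary.

\begin{Thm}[Ancel-Guilbault]
Suppose that two open $n$-manifolds, $n\geq 5$, have Z-compactifications with homeomorphic boundaries. Then the union of the two compactifications along their boundaries is a closed $n$-manifold.
\end{Thm}

From now on $W$ and $W'$ are the thickenings of Lemma 2.1.

\begin{Prop}
The space $\Sigma=B_{W'}$ is homeomorphic to $S^{m+2}$.
\end{Prop}

\begin{proof}
The space $\Sigma$ is the double of $\bar X_W$ along $B_W$. By Lemma 2.2 and Theorem 2.1, it is a closed manifold of dimension $n=m+2$.

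The contractible manifold $W$ has connected boundary, so its double is simply connected. Hence $\Sigma-Z=\partial W'\times\R^2$ is simply connected. As $\dim Z\leq n-2$, the set $Z$ is nowhere dense and separates no connected open subset of $\Sigma$. Every loop can therefore be pushed off $Z$, and $\Sigma$ is simply connected.

Since $\bar X_W$ is contractible, the Mayer-Vietoris sequence and the sequence of the pair $(\bar X_W,B_W)$ give, in reduced \v Cech cohomology,
$$\tilde H^q(\Sigma)\cong\tilde H^{q-1}(B_W)\cong H^q_c(\Int W\times\R^2).$$
By Poincar\'e duality the last group is $\mathbb Z$ for $q=n$ and is zero otherwise. Thus $\Sigma$ is a homotopy sphere of dimension at least five, and hence a sphere (Newman [16]).
\end{proof}

\begin{Prop}
The space $\bar X_{W'}$ is a disk with boundary $\Sigma$.
\end{Prop}

\begin{proof}
Attach $\D^{m+3}$ to $\bar X_{W'}$ along $\Sigma$. By Theorem 2.1 the result is a closed manifold. The sphere $\Sigma$ is a Z-set in the closure of each of its two sides, so small loops in its complement bound small disks in its complement. A codimension one submanifold with this property, in a manifold of dimension at least five, is locally flat (a theorem of \v Cernavski\u{\i} and Daverman, see [9]).

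Hence $\bar X_{W'}$ is a compact contractible manifold of dimension at least six, with simply connected boundary $\Sigma$. As in [10, Proposition 2.2], the topological h-cobordism theorem shows that it is a disk.
\end{proof}

The action on $\bar X_{W'}-Z=W'\times\R^2$ is free and proper. Taking $\Delta=Z$ completes the proof of Theorem 1.2.

\section{A flow on an inverse limit of spheres.}

The boundary in Theorem 1.3 will be $A\times S^1$, where $A$ is a compactum carrying a flow without fixed points. We obtain $A$ as an inverse limit of $3$-spheres under inessential maps. The use of inessential maps to remove fixed points goes back to Conner-Floyd [7], and the passage to a limit of periodic flows with growing periods is in the spirit of Anosov-Katok [3].

We regard $S^{2n-1}$ as the unit sphere of $\C^n$, with the Euclidean distance. A dot denotes the derivative along the Hopf flow $z\mapsto e^{it}z$. The next lemma is a Rokhlin type argument with two towers (compare [12]).

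\begin{Lem}[Speeding up the Hopf flow]
There is a constant $c\geq 1$, and for every $T\geq 1$ a smooth $cT$-Lipschitz map $Q_T:S^7\to S^3$, such that $|\dot Q_T-iTQ_T|\leq c$.
\end{Lem}

\begin{proof}
Let $g(z)=\operatorname{Re}(z_1+z_2^2+z_3^3+z_4^4)$. On each Hopf circle, $g$ is a non-zero trigonometric polynomial of mean zero. By compactness there is a $\delta>0$ such that $g$ takes values above $\delta$ and below $-\delta$ on every Hopf circle. Choose smooth real functions $\rho_1,\rho_2$ on $S^7$ with $\rho_1^2+\rho_2^2=1$, such that $\rho_1=0$ where $g\leq-\delta$ and $\rho_2=0$ where $g\geq\delta$.

Choose a smooth function $\zeta\geq 0$ which is positive exactly where $g<-\delta$. Its average $\bar\zeta$ over Hopf circles is positive, and $f=1-\zeta/\bar\zeta$ has mean zero on each circle. So
$$F_1(z)=\frac1{2\pi}\int_0^{2\pi}t\,f(e^{it}z)\,dt$$
satisfies $\dot F_1=f$. In particular $\dot F_1=1$ wherever $\rho_1\neq0$. In the same way we find a smooth real function $F_2$ with $\dot F_2=1$ wherever $\rho_2\neq 0$. Put
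$$Q_T=(\rho_1e^{iTF_1},\ \rho_2e^{iTF_2}).$$
Then $\dot Q_T-iTQ_T=(\dot\rho_1e^{iTF_1},\dot\rho_2e^{iTF_2})$. Both estimates follow, since the functions $\rho_j$ and $F_j$ do not depend on $T$.
\end{proof}

We fix the following constants for the rest of the paper, for $k\geq 0$:
$$\kappa=103c,\qquad \eps_k=\kappa^{-k-1},\qquad \omega_0=1,\qquad \omega_{k+1}=\eps_k\omega_k.$$
Let $H_k=Q_{1/\eps_k}$. Writing $\C^4=\C\times\C^2\times\C$, define $h_k:S^3\to S^3$ by $h_k(z)=H_k(0,z,0)$, and let
$$A=\{(z_0,z_1,\ldots)\in S^3\times S^3\times\cdots:\ z_k=h_k(z_{k+1})\text{ for all }k\}.$$
This is a non-empty compact metrizable space of dimension at most three. For $j\leq k$ put $h_{jk}=h_j\circ\cdots\circ h_{k-1}$ and $\delta_{jk}=c^{k-j}\eps_k\omega_j$. For fixed $j$, the numbers $\delta_{jk}$ decrease geometrically, with ratio $1/103$. Lemma 3.1 gives
\begin{equation}
\operatorname{Lip}(h_{jk})\leq c^{k-j}\frac{\omega_j}{\omega_k},\qquad
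\big|h_k(e^{i\omega_{k+1}t}z)-e^{i\omega_kt}h_k(z)\big|\leq c\,\eps_k\omega_k|t|.
\end{equation}

\begin{Prop}
The formula
\begin{equation}
(\varphi_tz)_j=\lim_{k\to\infty}h_{jk}(e^{i\omega_kt}z_k)
\end{equation}
defines a continuous flow $\varphi$ on $A$ without fixed points.
\end{Prop}

\begin{proof}
By (3.1), the terms of index $k$ and $k+1$ in (3.2) differ by at most $c\,\delta_{jk}|t|$. So the limit exists, locally uniformly in $(t,z)$, and defines a point of $A$. Summing over $k\geq j$ we get
\begin{equation}
|(\varphi_tz)_j-e^{i\omega_jt}z_j|\leq 2c\,\eps_j\omega_j|t|.
\end{equation}
By (3.1) and (3.3),
$$\big|h_{jk}\big(e^{i\omega_kt}(\varphi_sz)_k\big)-h_{jk}\big(e^{i\omega_k(t+s)}z_k\big)\big|\leq 2c\,\delta_{jk}|s|.$$
Letting $k\to\infty$ gives $\varphi_t\varphi_s=\varphi_{t+s}$, and clearly $\varphi_0=Id$. Finally, (3.3) gives $|(\varphi_\pi z)_0+z_0|\leq 2\pi/103<2$, so $\varphi_\pi z\neq z$.
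\end{proof}

Write $e_\theta=(-\sin\theta,\cos\theta)$. We let $v\in\R^2$ act on $Z=A\times S^1$ by
\begin{equation}
v\cdot(z,\theta)=(\varphi_{\langle v,e_\theta\rangle}z,\ \theta).
\end{equation}
By Proposition 3.1 this action has no fixed point, and $\dim Z\leq 4$.

\section{A weak EZ-structure without fixed points.}

In this section we prove Theorem 1.3, by realizing the action (3.4) as the boundary of a weak EZ-structure. Let $B$ be the closed unit ball of $\C^3$, and put
$$C=(S^1\times B)/(S^1\times\{0\}),\qquad P=C\times C,\qquad X=P\times\R^2.$$
The space $C$ is the cone on $S^1\times S^5$. As $S^1\times S^5$ embeds piecewise linearly in $S^7$, we may regard $C$ as a subpolyhedron of $\R^8$, and $P$ as a contractible subpolyhedron of $\R^{16}$. We write points of $C$ as $[\alpha,w]$, and call $[\alpha,0]$ the vertex. For $\xi=(\xi_0,\xi_1)\in P$ we read the index of $\xi_k$ modulo two. A point $x\in\R^2$ has polar coordinates $(R,\theta)$.

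We will attach $Z$ to $X$ by means of maps $\Pi_k$ to $S^3$, defined for large $R$. Two properties are needed. For the action to extend, $\Pi_k(\xi,\cdot)$ must be close to a wave of frequency $\omega_k$ running around the origin. For $Z$ to be a Z-set, we must be able to move points towards the origin without changing $\Pi_k$. A single wave does not have the second property, because it has to change its winding number as $R$ grows. We therefore surround such a wave by a ball of other waves, and let the radius of the ball increase towards the origin fast enough to absorb these changes.

Let $\vartheta$ be the $1$-form $R\,d\theta$, so that $\vartheta(v)=\langle v,e_\theta\rangle$.

\begin{Def}
A map $f$ from an annulus about the origin to $\C^n$ is an {\it $(\omega,e)$-wave} if, for every line segment $x(s)$ in the annulus parametrized by arc length, the function
$$s\longmapsto\exp\Big(-i\omega\int_{x[0,s]}\vartheta\Big)\,f(x(s))$$
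is $e$-Lipschitz. We call $e$ an {\it error} for $f$.
\end{Def}

Below, Lipschitz bounds for functions of $x$ are understood along segments. The following facts come from differentiating along a segment. In the first three, the frequency $\omega$ is fixed.
\begin{itemize}
\item[(W1)] Errors add under sums. If $f$ has error $e$, then $|f|$ is $e$-Lipschitz, and $f$ is $e$-Lipschitz on rays from the origin. If also $|f|\geq 1/3$, then $f/|f|$ has error $3e$.
\item[(W2)] If $f$ takes values in $S^1$ and has error $e$, and $g$ is $L$-Lipschitz with $|g|\leq M$, then $fg$ has error $L+Me$.
\item[(W3)] If $f_1,f_2$ are unit vectors with error $e$, and $\gamma$ is a real $L$-Lipschitz function, then $(\sin\gamma\,f_1,\ \cos\gamma\,f_2)$ has error $L+e$.
\item[(W4)] If $f$ is an $(\omega,e)$-wave with values in $S^7$, then $Q_T\circ f$ is a $(T\omega,\ cTe+c\omega)$-wave.
\end{itemize}

We now choose the radii. Put $\eta_k=\eps_k\omega_{k+1}$, and
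$$r_k=\kappa^{(k+k_0)^3},\qquad R_{k+1}=r_{k+1}+\frac1{\eta_k},\qquad M_k=4+\frac7{\eps_k}\log\frac{r_{k+1}}{r_k}.$$
Since $\omega_{k+1}=\kappa^{-(k+1)(k+2)/2}$, we can fix the integer $k_0$ so large that
\begin{equation}
M_k^2\leq\eps_k\eta_kr_k\qquad\text{for all }k\geq0.
\end{equation}
In particular $r_k\geq 16/(\eps_k\eta_k)$, and $r_{k+1}<R_{k+1}<r_{k+2}$. When a single index $k$ is under discussion we abbreviate
$$\eps=\eps_k,\qquad\omega=\omega_{k+1},\qquad\eta=\eta_k=\eps\omega,\qquad M=M_k.$$
Define a continuous non-increasing function $\mu=\mu_k$ by
$$\mu(R)=\begin{cases}
4+\frac7\eps\log(r_{k+1}/R) & \text{if } r_k\leq R\leq r_{k+1},\\
4-4\eta(R-r_{k+1}) & \text{if } r_{k+1}\leq R\leq R_{k+1},\\
0 & \text{if } R\geq R_{k+1}.
\end{cases}$$
It is $4\eta$-Lipschitz, and $0\leq\mu\leq M$.

\begin{Lem}[A reference wave]
There is an $(\omega,3\eta)$-wave $a_k:\{r_k\leq R\leq r_{k+1}\}\to S^5$ whose radial speed is at most $7/(\eps R)$, and which equals $(0,0,e^{i\lfloor\omega r_{k+1}\rfloor\theta})$ when $R=r_{k+1}$.
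\end{Lem}

\begin{proof}
Divide $[r_k,r_{k+1}]$ into intervals $[s,s']$ with $1+\eps/2\leq s'/s\leq1+\eps$. On such an interval put $\ell=\lfloor\omega s\rfloor$ and $\ell'=\lfloor\omega s'\rfloor$. Both $\ell/R$ and $\ell'/R$ differ from $\omega$ by at most $1/R+\eps\omega\leq2\eta$. So $e^{i\ell\theta}$ and $e^{i\ell'\theta}$ are $(\omega,2\eta)$-waves there. On the first half of the interval put
$$a_k=(\sin\gamma\,e^{i\ell'\theta},\ 0,\ \cos\gamma\,e^{i\ell\theta}),$$
with $\gamma$ increasing linearly in $R$ from $0$ to $\pi/2$. On the second half use the same formula with $\ell'$ in place of $\ell$, and with $\gamma$ decreasing linearly back to $0$. The radial speed is $|\gamma'|\leq2\pi/(\eps s)\leq7/(\eps R)\leq\eta$, and (W3) applies.
\end{proof}

We can now define the maps $\Pi_k:P\times\{R\geq r_k\}\to S^3$. First define a map $b_k$ from the same space to $S^5\subset\C^2\times\C$ by
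$$b_k=\begin{cases}
a_k & \text{if } r_k\leq R\leq r_{k+1},\\
(\sin\gamma\ \Pi_{k+1},\ \cos\gamma\ e^{i\lfloor\omega r_{k+1}\rfloor\theta}) & \text{if } r_{k+1}\leq R\leq R_{k+1},\\
(\Pi_{k+1},0) & \text{if } R\geq R_{k+1},
\end{cases}$$
where $\gamma=\frac\pi2\eta(R-r_{k+1})$. Next write $\xi_k=[\alpha,w]$, with $\theta-\alpha\in[-\pi,\pi]$. Let $\operatorname{pr}_\lambda$ be the nearest point projection of $\C^3$ onto the ball of radius $\lambda$ about $0$, and let $\psi(s)=\max(0,1-2s)$. Put
\begin{equation}
\begin{gathered}
u=R(\theta-\alpha),\qquad \lambda=\max(0,\ \mu(R)-\eta|u|),\\
Y=e^{i\omega u}\operatorname{pr}_\lambda(Mw),\qquad y=b_k+Y,\\
V=\big(e^{i\omega u}\psi(|y|),\ y\big)\in\C\times\C^3,\qquad \Pi_k=H_k(V/|V|).
\end{gathered}
\end{equation}
The recursion makes sense: $\Pi_{k+1}$ is used only where $R\geq r_{k+1}$, so each bounded region involves only finitely many indices.

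Where $\lambda>0$, inequality (4.1) gives
\begin{equation}
|u|/R\leq M/(\eta R)\leq\eps/M.
\end{equation}
So $u$ is a smooth function of $x$ and $\alpha$ there. It follows that $Y$ is continuous, and it vanishes when $\xi_k$ is the vertex. The first coordinate of $V$ vanishes when $|Y|\leq1/2$, because $|b_k|=1$. Hence $V$ is continuous as well. Finally $|V|\geq\max(\psi(|y|),|y|)\geq1/3$, so $\Pi_k$ is well defined and continuous. We note two features of the definition:
\begin{itemize}
\item If $R\geq R_{k+1}$, then $Y=0$ and $\Pi_k=h_k\circ\Pi_{k+1}$.
\item If $R\leq R_{k+1}$, then $b_k$ does not depend on $\xi_k$. Indeed, for $R<r_{k+2}$ the map $\Pi_{k+1}$ depends only on $\xi_{k+1}$ and $x$.
\end{itemize}

The rest of the proof is divided into five claims.

\begin{Claim}[Wave estimate]
For every $\xi\in P$, the map $\Pi_k(\xi,\cdot)$ is an $(\omega_k,\kappa\omega_{k+1})$-wave. Moreover, if $r_k\leq R'\leq R\leq R_{k+1}$, then
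\begin{equation}
|b_k(\xi,R,\theta)-b_k(\xi,R',\theta)|\leq\mu(R')-\mu(R).
\end{equation}
\end{Claim}

\begin{proof}
We work in a bounded region and use downward induction on $k$. Since $\kappa\omega_{k+2}=\eta$, we may assume that $\Pi_{k+1}$ is an $(\omega,\eta)$-wave. Until the last step, all errors refer to the frequency $\omega$.

On $[r_{k+1},R_{k+1}]$ we have $R-r_{k+1}\leq\eps R$. As in Lemma 4.1, $e^{i\lfloor\omega r_{k+1}\rfloor\theta}$ has error $2\eta$ there. Also $\gamma'\leq 2\eta$. By (W3) and Lemma 4.1, $b_k$ has error $4\eta$ on its whole domain. Its radial speed is at most $7/(\eps R)$ on $[r_k,r_{k+1}]$, and at most $4\eta$ on $[r_{k+1},R_{k+1}]$. In both cases the bound equals $-\mu'$, which proves (4.4).

Now $du=\vartheta+(u/R)\,dR$. Where $\lambda>0$, it follows from (4.3) that $u$ is $2$-Lipschitz and that $e^{i\omega u}$ has error $\eta/M$. So $\lambda$ is $6\eta$-Lipschitz, and so is $\operatorname{pr}_\lambda(Mw)$. Where $\lambda=0$, both $Y$ and the first coordinate of $V$ vanish. From (W1) and (W2) we obtain in turn:
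\begin{itemize}
\item $Y$ has error $7\eta$, and $y$ has error $11\eta$.
\item $\psi(|y|)$ is $22\eta$-Lipschitz, and $e^{i\omega u}\psi(|y|)$ has error $23\eta$.
\item $V$ has error $34\eta$, and $V/|V|$ has error $102\eta$.
\end{itemize}
By (W4) with $T=1/\eps$, the map $\Pi_k$ is a wave of frequency $\omega/\eps=\omega_k$, with error $102c\,\eta/\eps+c\omega=\kappa\omega_{k+1}$.
\end{proof}

Extend each $\Pi_k$ to a continuous map from $X$ to the closed unit ball of $\C^2$. Embed $X$ in the product of its one point compactification, a $2$-disk and countably many balls, by
$$q=(\xi,x)\longmapsto\Big(q,\ \frac{x}{1+|x|},\ \Pi_0(q),\ \Pi_1(q),\ldots\Big).$$
Let $\bar X$ be the closure of the image. It is compact and metrizable. For $k\geq1$, $z\in S^3$ and $\theta\in S^1$, put
$$\sigma_k(z,\theta)=\Big[\theta,\ \frac{(z,0)-a_k(R_k,\theta)}{M_k}\Big]\in C.$$

\begin{Claim}[The boundary]
We have $\bar X-X=A\times S^1=Z$. A sequence in $X$ converges to $(z,\theta)$ exactly when its radii tend to infinity, its angles tend to $\theta$, and $\Pi_k$ tends to $z_k$ along it for every $k$.
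\end{Claim}

\begin{proof}
Since $\Pi_k=h_k\circ\Pi_{k+1}$ for large $R$, every point of $\bar X-X$ lies in $A\times S^1$. Conversely, let $(z,\theta)\in A\times S^1$. Consider a point of $X$ with polar coordinates $(R_k,\theta)$ and with $\xi_k=\sigma_k(z_{k+1},\theta)$. At this point $u=0$ and $\lambda\geq4$, so that $y=(z_{k+1},0)$ and $\Pi_k=z_k$. These points converge to $(z,\theta)$ as $k\to\infty$. The description of convergence is the definition of the topology.
\end{proof}

We extend $\Pi_k$ and $\theta$ continuously over $Z$ in the obvious way, and give the points of $Z$ infinite radius.

\begin{Claim}[The action extends]
Translation on $X$ and the action (3.4) on $Z$ form a continuous action of $\R^2$ on $\bar X$.
\end{Claim}

\begin{proof}
Let $q_n=(\xi^n,x_n)\in X$ converge to $(z,\theta)$, let $v_n\to v$, and put $\tau=\langle v,e_\theta\rangle$. We must show that $v_n\cdot q_n\to(\varphi_\tau z,\theta)$. The angle of $x_n+v_n$ tends to $\theta$. The integral of $\vartheta$ over the segment from $x_n$ to $x_n+v_n$ tends to $\tau$. By Claim 1, for every $k$,
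$$\limsup_{n}\big|\Pi_k(v_n\cdot q_n)-e^{i\omega_k\tau}z_k\big|\leq\kappa\,\eps_k\omega_k|v|.$$
Applying $h_{jk}$ and using (3.1), we get
$$\limsup_{n}\big|\Pi_j(v_n\cdot q_n)-h_{jk}(e^{i\omega_k\tau}z_k)\big|\leq\kappa\,\delta_{jk}|v|.$$
Letting $k\to\infty$ and comparing with (3.2) shows that $\Pi_j(v_n\cdot q_n)\to(\varphi_\tau z)_j$.
\end{proof}

It remains to push $\bar X$ off $Z$. We do this one annulus at a time. Let $X_k=P\times\{R\leq R_k\}$.

\begin{Claim}[Moving inwards]
For each $k\geq1$ there is a homotopy $L^k_t:X_{k+1}\to X_{k+1}$, with $L^k_0=Id$, such that:
\begin{itemize}
\item[(a)] It is stationary where $R\leq r_k$. It preserves $\theta$ and $\xi_{k+1}$. The radius of a point does not increase, and it ends at $\min(R,R_k)$.
\item[(b)] It preserves $\Pi_j$ for every $j\leq k$.
\item[(c)] On points with $R=R_{k+1}$, the map $L^k_1$ replaces $\xi_k$ by $\sigma_k(\Pi_{k+1},\theta)$.
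\end{itemize}
\end{Claim}

\begin{proof}
The homotopy has three steps, each of which preserves the vector $V$ of (4.2). In the first two steps we change only $\xi_k=[\alpha,w]$, on the region $r_k\leq R\leq R_{k+1}$. This does not affect $b_k$.

{\it Step 1.} Move $w$ along a straight line to $\operatorname{pr}_\lambda(Mw)/M$. This does not change $Y$ or $V$. Afterwards
$$\xi_k=[\theta-u/R,\ e^{-i\omega u}Y/M],\qquad|Y|\leq\lambda.$$

{\it Step 2.} Choose a continuous function $\zeta:[0,\infty)\to[0,1]$ which is $1$ on $[0,1/4]$ and $0$ on $[1/2,\infty)$. For $t\in[0,1]$ put $u_t=(1-t\zeta(|Y|))u$, and replace $\xi_k$ by
$$[\theta-u_t/R,\ e^{-i\omega u_t}Y/M].$$
This is continuous also where $Y=0$, since it tends to the vertex there. Decreasing $|u|$ does not decrease $\lambda$, so $Y$ is unchanged. The value of $u$ changes only when $|Y|<1/2$, and then $\psi(|y|)=0$. So $V$ is unchanged.

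Put $u^*=(1-\zeta(|Y|))u$. This is a continuous function of the original point, because it vanishes when $|Y|\leq1/4$. We have
\begin{equation}
|Y|\leq\mu(R)-\eta|u^*|.
\end{equation}
For $Y\neq0$ this follows from $0<|Y|\leq\lambda$, and for $Y=0$ it follows from $u^*=0$.

We perform Steps 1 and 2 in full where $R\geq R_k$. Where $r_k\leq R\leq R_k$ we stop them after the fraction $(R-r_k)/(R_k-r_k)$ of their total duration. Where $R\leq r_k$ we do nothing.

{\it Step 3.} Points with $R\leq R_k$ stay fixed. A point with $R\geq R_k$ is moved by letting its radius $R'$ decrease linearly from $R$ to $R_k$. We keep $\theta$, $\xi_{k+1}$, $u^*$ and $y$ fixed, and put
$$Y'=y-b_k(\xi,R',\theta),\qquad\xi_k=[\theta-u^*/R',\ e^{-i\omega u^*}Y'/M].$$
By (4.4) and (4.5),
$$|Y'|\leq|Y|+\mu(R')-\mu(R)\leq\mu(R')-\eta|u^*|.$$
Thus $|Y'|\leq M$, and $\xi_k$ is a point of $C$. The same inequality shows that the projection in (4.2) has no effect at the new point. If $Y'\neq0$, the new point therefore has $u=u^*$ and the original value of $y$. If $Y'=0$, it again has the original value of $y$, and $\psi(|y|)=0$. In both cases $V$ is unchanged.

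Property (a) is clear. The map $\Pi_k$ is preserved because $V$ is. For $j<k$ and $R\geq R_k$ we have $\Pi_j=h_{jk}\circ\Pi_k$. For $j<k$ and $r_k\leq R\leq R_k$, the map $\Pi_j$ is determined by $x$, $\xi_{k-1}=\xi_{k+1}$ and $\Pi_k$, none of which changes. This proves (b). Finally, if $R=R_{k+1}$, then $Y=0$, $u^*=0$ and $y=(\Pi_{k+1},0)$. Since $b_k=a_k$ at radius $R_k$, we obtain (c).
\end{proof}

\begin{Claim}[Z-set]
There is a homotopy $G_t:\bar X\to\bar X$ with $G_0=Id$ and $G_t(\bar X)\subset X$ for $t>0$.
\end{Claim}

\begin{proof}
For $k\geq1$ define $\Phi_k:X\to X_k$ by
$$\Phi_k=L^k_1\circ L^{k+1}_1\circ L^{k+2}_1\circ\cdots.$$
On each bounded set all but finitely many factors are the identity, so $\Phi_k$ is well defined and continuous. It preserves $\theta$, and it preserves $\Pi_j$ for $j\leq k$.

Suppose that $q$ has radius at least $R_{k+2}$. Then $\Phi_{k+2}(q)$ has radius $R_{k+2}$, and the same values of $\theta$ and $\Pi_{k+2}$ as $q$. Applying (c) twice, we see that $\Phi_k(q)$ is the point with polar coordinates $(R_k,\theta)$ and with
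$$\xi_{k+1}=\sigma_{k+1}(\Pi_{k+2}(q),\theta),\qquad\xi_k=\sigma_k(h_{k+1}\Pi_{k+2}(q),\theta).$$
Both coordinates of $P$ have thus been replaced by continuous functions of $\Pi_{k+2}(q)$ and $\theta$. The same formulas therefore extend $\Phi_k$ to a continuous map $\bar X\to X_k$. By continuity, the extension still preserves $\theta$ and the $\Pi_j$ with $j\leq k$, and $\Phi_k=L^k_1\circ\Phi_{k+1}$.

As $t$ runs from $2^{-k}$ to $2^{-k+1}$, let $G_t$ run through the homotopy $L^k_s\circ\Phi_{k+1}$ from $\Phi_{k+1}$ to $\Phi_k$. Put $G_0=Id$. Only continuity at $t=0$ has to be checked. On a bounded subset of $X$, the map $G_t$ is the identity for small $t$. For $t\leq2^{-k+1}$ and any $q\in\bar X$ of radius $R$, the point $G_t(q)$ has radius at least $\min(R,R_k)$. It also has the same values of $\theta$ and of $\Pi_0,\ldots,\Pi_k$ as $q$. By Claim 2, this gives continuity at the points of $Z$.
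\end{proof}

By Claim 5, $Z$ is a Z-set in $\bar X$, and $\bar X$ is dominated through arbitrarily small homotopies by the contractible polyhedron $X$. So $\bar X$ is a contractible ANR [11]. It is finite dimensional, since $X$ and $Z$ are. Together with Claim 3, this shows that $(\bar X,Z)$ is a weak EZ-structure on $\R^2$ with fiber $P\subset\R^{16}$. We saw in section 3 that $\dim Z\leq4$ and that the action on $Z$ has no fixed point. This proves Theorem 1.3, and with it Theorem 1.1.

\section{Concluding remarks.}

Each one parameter subgroup of $\R^2$ must have fixed points on the disk, and in our example they are easy to locate. The line through $v\neq0$ fixes $A\times\{\theta\}$ for the two angles $\theta$ with $e_\theta\perp v$. Different lines have disjoint fixed sets, and all of these lie in $\Delta$.

The main remaining question is whether there is a counterexample generated by commuting $C^1$ or $C^\infty$ vector fields. Our action is free and proper away from a compact set of dimension at most four. However, the manifold structure near that set comes from a recognition theorem, which gives no control on derivatives. We do not know whether it can be replaced by an explicit smooth construction.

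It would also be interesting to find the least dimension in which the Question has a negative answer. We have made no effort to lower the number $18$. The group $\R^2$ cannot act on $\D^3$ without fixed points, by Lima's theorem applied to the boundary. Can it act without fixed points on $S^4$? More generally, does every closed manifold of sufficiently large dimension carry such an action? For background on the smoothing theory that a differentiable version would have to confront, see Kirby-Siebenmann [13].

\section{Bibliography}

\noindent [1] Alvarez, S., Bonatti, C. \& Santiago, B. {\it Existence of common zeros for commuting vector fields on 3-manifolds II. Solving global difficulties}. Proc. London Math. Soc. 121 (2020), pp. 828--875.

\vskip 5pt
\noindent [2] Ancel, F.D. \& Guilbault, C.R. {\it $\mathcal Z$-compactifications of open manifolds}. Topology 38 (1999), pp. 1265--1280.

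\vskip 5pt
\noindent [3] Anosov, D.V. \& Katok, A.B. {\it New examples in smooth ergodic theory. Ergodic diffeomorphisms}. Trans. Moscow Math. Soc. 23 (1970), pp. 1--35.

\vskip 5pt
\noindent [4] Bestvina, M. {\it Local homology properties of boundaries of groups}. Michigan Math. J. 43 (1996), pp. 123--139.

\vskip 5pt
\noindent [5] Bonatti, C. {\it Champs de vecteurs analytiques commutants, en dimension 3 ou 4: existence de z\'eros communs}. Bol. Soc. Brasil. Mat. 22 (1992), pp. 215--247.

\vskip 5pt
\noindent [6] Bonatti, C. \& Santiago, B. {\it Existence of common zeros for commuting vector fields on three manifolds}. Ann. Inst. Fourier 67 (2017), pp. 1741--1781.

\vskip 5pt
\noindent [7] Conner, P.E. \& Floyd, E.E. {\it On the construction of periodic maps without fixed points}. Proc. Amer. Math. Soc. 10 (1959), pp. 354--360.

\vskip 5pt
\noindent [8] Cohen, M.M. {\it A general theory of relative regular neighborhoods}. Trans. Amer. Math. Soc. 136 (1969), pp. 189--229.

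\vskip 5pt
\noindent [9] Daverman, R.J. {\it Locally nice codimension one manifolds are locally flat}. Bull. Amer. Math. Soc. 79 (1973), pp. 410--413.

\vskip 5pt
\noindent [10] Farrell, F.T. \& Lafont, J.-F. {\it EZ-structures and topological applications}. Comment. Math. Helv. 80 (2005), pp. 103--121.

\vskip 5pt
\noindent [11] Hanner, O. {\it Some theorems on absolute neighborhood retracts}. Ark. Mat. 1 (1951), pp. 389--408.

\vskip 5pt
\noindent [12] Hirshberg, I., Winter, W. \& Zacharias, J. {\it Rokhlin dimension and $C^*$-dynamics}. Comm. Math. Phys. 335 (2015), pp. 637--670.

\vskip 5pt
\noindent [13] Kirby, R.C. \& Siebenmann, L.C. {\it Foundational essays on topological manifolds, smoothings, and triangulations}. Ann. of Math. Stud. 88, Princeton University Press, 1977.

\vskip 5pt
\noindent [14] Lima, E.L. {\it Common singularities of commuting vector fields on 2-manifolds}. Comment. Math. Helv. 39 (1964), pp. 97--110.

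\vskip 5pt
\noindent [15] Molino, P. \& Turiel, F.J. {\it Une observation sur les actions de $\R^p$ sur les vari\'et\'es compactes de caract\'eristique non nulle}. Comment. Math. Helv. 61 (1986), pp. 370--375.

\vskip 5pt
\noindent [16] Newman, M.H.A. {\it The engulfing theorem for topological manifolds}. Ann. of Math. 84 (1966), pp. 555--571.

\vskip 5pt
\noindent [17] Oliver, R. {\it Fixed-point sets of group actions on finite acyclic complexes}. Comment. Math. Helv. 50 (1975), pp. 155--177.

\vskip 5pt
\noindent [18] Plante, J.F. {\it Fixed points of Lie group actions on surfaces}. Ergodic Theory Dynam. Systems 6 (1986), pp. 149--161.

\end{document}
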